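\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sech}{\operatorname{sech}}

\begin{document}
\title{The KdV Equation on the Range of the Miura Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Korteweg--de Vries equation on the line for rough data that need not decay. Solutions that are Miura images of mKdV solutions are shown to be unique, with no condition at infinity. They exist globally for all data in the uniformly local Sobolev spaces $H^s_{\ul}$, $s>-1/2$, and in particular for all bounded data. For $s>-1/4$ we find the exact time up to which the solution is a weak solution in $L^2_{\loc}$. This time is infinite if $s>0$, and it is zero for a certain continuous almost periodic function.
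\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and Main Results}

Let $B(r)=r'+r^2$ be the Miura map and let $L_q=-d^2/dx^2+q$. Potentials are real, and primes denote $x$-derivatives. With
\[
\operatorname{KdV}(u)=u_t+u'''-6uu',\qquad \operatorname{mKdV}(v)=v_t+v'''-6v^2v',
\]
Miura's identity reads
\begin{equation}\label{miura}
\operatorname{KdV}(B(v))=(\partial_x+2v)\operatorname{mKdV}(v).
\end{equation}
Kappeler, Perry, Shubin and Topalov \cite{KPST} proved that $q\in H^{-1}_{\loc}(\R)$ lies in $B(L^2_{\loc})$ if and only if $L_q\ge0$. For data in the much smaller set $B(L^2(\R))$ they constructed global weak solutions of KdV. Killip and Vi\c{s}an \cite{KV} later proved well-posedness in $H^{-1}(\R)$. For general bounded data, global solutions are known when sufficiently many derivatives are bounded \cite{Ko,KKZ}. We ask how much more of the range of $B$ can be reached.

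Local spaces on $[0,T)\times\R$ refer to compact subsets, which may meet $t=0$. We call $v$ an \emph{admissible} solution of mKdV on $[0,T)$ if $v=w'$ for a real continuous function $w$ on $[0,T)\times\R$, and
\begin{equation}\label{adm}
v\in L^3_{\loc}\cap L^2_{\loc}([0,T);H^{1/2}_{\loc}),\qquad v(0)\in L^2_{\loc},\qquad w_t+w'''=2v^3
\end{equation}
in the sense of distributions. A \emph{Miura solution} of KdV is a distribution
\[
u(t,x)=B(v)(t,x-6ct)-c,\qquad c\in\R,\quad v\text{ admissible}.
\]
It is defined at $t=0$ and at almost every later time, and $L_{u(t)}\ge-c$. The solutions of \cite{KPST} are Miura solutions, and so is every bounded weak solution (Lemma \ref{bounded}). Negative times are covered by the symmetry $(t,x)\mapsto(-t,-x)$.

Our first result involves no restriction on growth at infinity.

\begin{theorem}\label{T1}
Two Miura solutions on $[0,T)$ with the same initial value coincide.
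\end{theorem}

For $0<\alpha<1$, let $X_\alpha$ be the space of real distributions $u_0$ which, for every $N\ge1$, can be written as
\begin{equation}\label{X}
u_0=f'+g,\qquad \sup_y\int_y^{y+N^2}(f^2+N^{-2}g^2)\,dx\le CN^\alpha,
\end{equation}
with $C$ independent of $N$. Let $H^s_{\ul}$ and $L^r_{\ul}$ denote the uniformly local spaces. Splitting at frequency $N$ shows that
\[
H^{-1}(\R)+H^{-\alpha/2}_{\ul}\subset X_\alpha .
\]

\begin{theorem}\label{T2}
Every $u_0\in X_\alpha$, $\alpha<1$, is the initial value of a unique Miura solution on $[0,\infty)$. If a bounded sequence in $X_\alpha$ converges in $H^{-1}_{\loc}$, then the corresponding solutions converge, as distributions, to the solution with the limiting data.
\end{theorem}

A \emph{weak solution} is a function $u\in L^2_{\loc}$ with $u_t+u'''=3(u^2)'$. Next we decide when the solution of Theorem \ref{T2} is one. Let $D=-i\partial_x$, and let $T_*(u_0)$ be the supremum of those $T\ge0$ for which
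\begin{equation}\label{crit}
\int_1^\infty\!\!\int_0^{3TN^2}|\beta(D/N)u_0(x)|^2\,dx\,\frac{dN}{N^3}<\infty
\end{equation}
for all real even $\beta\in C_0^\infty(\{|\xi|>1\})$. Linear waves of frequency $\xi$ travel to the left with speed $3\xi^2$. Thus \eqref{crit} measures, in $H^{-1}$, the waves that reach the origin by time $T$.

\begin{theorem}\label{T3}
Let $u_0\in X_\alpha$ with $\alpha<1/2$, let $u$ be its Miura solution, and let $0<T\le\infty$. Then $u\in L^2_{\loc}([0,T)\times\R)$ if and only if $T\le T_*(u_0)$. In that case $u$ is a weak solution on $[0,T)$ and $u\in C([0,T);H^{-1}_{\loc})$.
\end{theorem}

\begin{corollary}\label{C}
(i) Every $u_0\in H^{-1}(\R)+H^s_{\ul}$, $s>0$, generates a global weak solution.

(ii) There is a Bohr almost periodic function $u_0$ with $T_*(u_0)=0$. On no interval $[0,T)$ is it the initial value of a bounded weak solution, or of a Miura solution in $L^2_{\loc}$.
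\end{corollary}

So the condition $s>0$ in (i) is sharp, and the existence theorem of \cite{KPST} does not extend to all of $B(L^2_{\loc})$. Even Miura solutions need not exist on that set.

\begin{theorem}\label{T4}
If a Miura solution on $[0,T)$ has $u(0,x)\ge\gamma x$ for large $x$, where $\gamma>0$, then $T\le1/(6\gamma)$. In particular, $x^2\in B(L^2_{\loc})$ is not the initial value of any Miura solution.
\end{theorem}

These results stop short of describing all data in $B(L^2_{\loc})$ for which a solution exists. We do not treat $H^s_{\ul}$ for $-1\le s\le-1/2$, or general data of sublinear growth. Nor do we claim uniqueness among all weak solutions in $L^2_{\loc}$. Earlier work and the origins of the methods are discussed in Appendix \ref{rel}.

\section{Preliminaries}

\subsection{A First-Order System}
Let $w$ be real and continuous on $\R$, let $v=w'$, and consider
\begin{equation}\label{xsys}
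Y'=UY,\qquad U=-\kappa\begin{pmatrix}0&e^{-2w}\\ e^{2w}&0\end{pmatrix},\qquad
Y=\begin{pmatrix}y_1\\y_2\end{pmatrix}=\begin{pmatrix}e^{-w}\psi\\ e^{w}\varphi\end{pmatrix}.
\end{equation}
If $v\in L^2_{\loc}$, this says that $\psi'=v\psi-\kappa\varphi$ and $\varphi'=-v\varphi-\kappa\psi$. For $\kappa\ne0$ it is then equivalent to $L_{B(v)}\psi=-\kappa^2\psi$.

Let $\re\kappa>0$. The function $M=\re(\psi\bar\varphi)$ satisfies
\begin{equation}\label{M}
M'=-\re\kappa\,(|\psi|^2+|\varphi|^2)\le-2\re\kappa\,|M| .
\end{equation}
Weyl's nested discs therefore give solutions $Y_\pm$ with $\pm M>0$ on $\R$, the \emph{Weyl solutions}. By \eqref{M}, $\psi_\pm$ and $\varphi_\pm$ are square integrable at $\pm\infty$. Since Wronskians are constant, $Y_\pm$ is unique up to a factor. It can be chosen analytic in $\kappa$ and real for real $\kappa$. Define $\theta_\pm$ by
\[
e^{2\theta_\pm}=\pm\psi_\pm/\varphi_\pm,\qquad|\operatorname{Im}\theta_\pm|<\pi/4,
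\]
and write $\theta=\theta_+$, $\chi=\frac12\log(\psi_+\varphi_+)$, $S=\cosh2\theta$ and $\rho=\sinh^2\theta$. Then
\begin{equation}\label{ric}
\theta_\pm'=v\pm\kappa\sinh2\theta_\pm,\qquad \chi'=-\kappa S=-\kappa(1+2\rho),\qquad\psi_+=e^{\chi+\theta}.
\end{equation}
Statements about $Y_+$ have mirror images for $Y_-$, which we use without comment.

\subsection{The Riccati Equation}
Put $K=(\partial_x-2\kappa)^{-1}$ and $\Gamma=|\kappa|/\re\kappa$. The convolution kernel of $\kappa K$ has $L^1$ norm $\Gamma/2$.

\begin{lemma}\label{pert}
(a) If $w=\tilde w$ on $[x,x+1]$, then $|\sinh(\theta-\tilde\theta)(x)|\le e^{-\re\kappa}/\re\kappa$.

(b) Let $w$ be bounded and $\theta^0=Kv$. If $\Gamma\|\theta^0\|_\infty^2$ is less than a small absolute constant, then $\theta=\theta^0+r$, where
\begin{equation}\label{r}
r=\kappa K(\sinh2\theta-2\theta),\qquad r'=2\kappa K\big((S-1)\theta'\big).
\end{equation}
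Moreover $\|\theta\|\le2\|\theta^0\|$ and $\|\theta'\|\le2\|(\theta^0)'\|$ in every $L^p$ or uniformly local $L^p$ norm.
\end{lemma}

\begin{proof}
(a) The Wronskian of $Y_+$ and $\tilde Y_+$ is constant on $[x,x+1]$. At $x$ its modulus is at least $2|\sinh(\theta-\tilde\theta)|(M\tilde M)^{1/2}$. Average it over $[x+\frac12,x+1]$, and use the Cauchy--Schwarz inequality and \eqref{M}. This bounds it by $2e^{-\re\kappa}(M\tilde M)^{1/2}(x)/\re\kappa$.

(b) The equation $\theta=\theta^0+\kappa K(\sinh2\theta-2\theta)$ is solved by contraction in the ball of radius $2\|\theta^0\|_\infty$ in $L^\infty$, and every iterate obeys the stated bounds. The fixed point solves \eqref{ric} and is small. It thus defines a solution of \eqref{xsys} with $M>0$, which must be $Y_+$.
\end{proof}

\subsection{Inverting the Miura Map on $X_\alpha$}
For $N\ge1$ put
\[
p_N=4N^2(4N^2-\partial_x^2)^{-1}v,\qquad h_N=v-p_N .
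\]

\begin{lemma}\label{inv}
Let $u_0\in X_\alpha$. There are $c$ and $v_0\in L^2_{\ul}$ with $B(v_0)=u_0+c$ and
\begin{equation}\label{Q}
\sup_y\int_y^{y+N^2}\big(h_N^2+N^{-2}(p_N'^2+p_N^4)\big)\,dx\le CN^\alpha,\qquad N\ge1 .
\end{equation}
Moreover $v_0$ is an $L^2_{\loc}$ limit of functions in $C_0^\infty$ that satisfy \eqref{Q} uniformly. Both $c$ and $C$ depend only on $\alpha$ and the constant in \eqref{X}.
\end{lemma}

\begin{proof}
The case $N=1$ of \eqref{X} gives $L_{u_0}\ge-c$ for some $c$. Hence $u_0+c=B(v_0)$ with $v_0\in L^2_{\loc}$, by \cite[Theorem 1.1]{KPST}. Testing this equation with translates of the square of a bump function gives $v_0\in L^2_{\ul}$.

Fix $N$, take $f,g$ from \eqref{X}, and let $\|\cdot\|$ be the supremum of the $L^2$ norms over intervals of length $N^2$. The function $F=(\partial_x-N)^{-1}f^2$ satisfies $\|F\|_\infty\lesssim N^\alpha$ and $\|F\|^2\lesssim N^{2\alpha-1}$. Put $h=f-F$ and $p=v_0-h$. Then $\|h\|^2\lesssim N^\alpha$ and
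\[
p'+p^2=g+c+NF+2fF-F^2-2ph .
\]
Since $p\in L^2_{\ul}$ and $p'\in L^1_{\ul}$, the function $p$ is bounded. So $Z=\|p'\|^2+\|p^2\|^2$ is finite. Square the equation, integrate against $\sech((x-y)/N^2)$, and integrate $2p'p^2$ by parts. The result is
\[
Z\lesssim N^{2+\alpha}+N^\alpha\|p\|_\infty^2 .
\]
We also have
\begin{equation}\label{cube}
\|p\|_\infty^3\lesssim1+\sup_y\int_y^{y+1}(p'^2+p^4),
\end{equation}
because $|(p^3)'|\le\frac32(p'^2+p^4)$. Hence $Z\lesssim N^{2+\alpha}$.

The bounds for $h$ and $p$ survive multiplication by smooth cutoffs with bounded derivative, and also mollification. They imply \eqref{Q}. Indeed, $p$ contributes $O(N^{-1}\|p'\|)$ to $\|h_N\|$. The contribution of $h$ to $p_N$ is $O(N^{1/2}\|h\|)$ in $L^\infty$, and its derivative has norm $O(N\|h\|)$.
\end{proof}

\section{Weyl Solutions and Uniqueness}

In this section we prove Theorem \ref{T1}. Let $v$ be admissible. We supplement \eqref{xsys} with the second Lax equation, written so that it contains no derivatives of $v$:
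\begin{equation}\label{tsys}
Y_t+Y'''=VY,\qquad V=-6\kappa^2v\sigma_3+(6v^2-3\kappa^2)U,\qquad\sigma_3=\operatorname{diag}(1,-1).
\end{equation}
In the unknowns $(y_1,\kappa y_2)$, both systems are polynomial in $\kappa^2$.

\begin{lemma}\label{lax}
Each solution of \eqref{xsys} at $t=0$ extends uniquely to a continuous solution of \eqref{xsys} and \eqref{tsys} on $[0,T)\times\R$. The map $Y(0)\mapsto Y(t)$ is invertible. In the unknowns $(y_1,\kappa y_2)$, the map $Y(0,0)\mapsto Y(t,x)$ is an entire function of $\kappa^2$ of finite order.
\end{lemma}

\begin{proof}
We work in these unknowns, on a compact rectangle. Let $\phi\ge0$ be a bump function of integral one and width $c_0/(1+|\kappa|^2)$. If $c_0$ is small, a solution of \eqref{xsys} is determined by its average $a=\int\phi Y$. So $Y=\Phi a$, with $\Phi(t,x)$ continuous. We have $|\Phi|\le2$ on $\operatorname{supp}\phi$, and $\log|\Phi|\lesssim1+|\kappa|^2$ on the rectangle. Testing \eqref{tsys} with $\phi$ gives
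\begin{equation}\label{ode}
\dot a=\Omega a,\qquad\Omega=\int(\phi'''+\phi V)\Phi\,dx,\qquad\|\Omega\|_{L^1_t}\le C(1+|\kappa|)^C .
\end{equation}
This gives uniqueness, invertibility, analyticity and the growth bound. It remains to show that the function $Y$ defined by \eqref{ode} solves \eqref{tsys}.

Mollify $w$ in $x$ and define $Y_\eps$ from $w_\eps$ in the same way, so that $Y_\eps\to Y$ uniformly. By \eqref{adm},
\[
R_\eps:=\partial_tw_\eps+w_\eps'''-2v_\eps^3=2\big((v^3)_\eps-v_\eps^3\big)\to0\quad\text{in }L^1_{\loc}.
\]
Let $Z_\eps=\partial_tY_\eps+Y_\eps'''-V_\eps Y_\eps$. Then $\int\phi Z_\eps=0$, and a direct computation using \eqref{xsys} gives
\[
Z_\eps'=U_\eps Z_\eps-2R_\eps\sigma_3U_\eps Y_\eps .
\]
Hence $Z_\eps\to0$ in $L^1_{\loc}$.
\end{proof}

The same approximation justifies the product and chain rules below. Since $y_1'y_2'=\kappa^2y_1y_2$, the product $\cN=y_1y_2=\psi\varphi$ satisfies
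\begin{equation}\label{N}
\cN_t+\cN'''=6v^2\cN' .
\end{equation}
The next lemma is the reason why no condition at infinity is needed.

\begin{lemma}\label{weyl}
For $\re\kappa>0$, the map $Y(0)\mapsto Y(t)$ takes $Y_\pm$ to a multiple of $Y_\pm$.
\end{lemma}

\begin{proof}
By analyticity we may assume that $\kappa$ and $Y$ are real. Put $\Sigma=-\cN'=\kappa(\psi^2+\varphi^2)$. For almost every $t$ we have $|\Sigma'|\le2(|v|+\kappa)\Sigma$. Let $\phi$ be a translate of the function equal to $\cos^6x$ on $|x|\le\pi/2$ and to zero elsewhere. Then $\phi'^2/\phi=\frac65(\phi''+6\phi)$, so
\begin{align*}
\int\phi''\Sigma=-\int\phi'\Sigma'&\le\int\Big(\frac5{12}\frac{\phi'^2}{\phi}+\frac{12}5(|v|+\kappa)^2\phi\Big)\Sigma\\
&\le\frac12\int\phi''\Sigma+\int(3+3v^2+12\kappa^2)\phi\Sigma .
\end{align*}
With $\lambda=6+24\kappa^2$ and $\phi=\phi(x-y-\lambda t)$, equation \eqref{N} now gives
\[
\frac d{dt}\int\phi\,\cN\,dx=\int(\phi''-6v^2\phi-\lambda\phi)\Sigma\,dx\le0 .
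\]
Suppose that $\cN(t)>0$ on $\R$. Then $\cN(0)$ has positive integral against every translate of $\phi$. As $\cN(0)$ is strictly decreasing, it is positive. So the preimage of $Y_+(t)$ is a multiple of $Y_+(0)$. In the same way, $\cN(0)<0$ on $\R$ implies $\cN(t)<0$ on $\R$.
\end{proof}

From now on $Y_\pm$ is normalized so as to solve \eqref{tsys}. Inserting $\cN=e^{2\chi}$ in \eqref{N} and using \eqref{ric}, we obtain
\begin{equation}\label{law}
\begin{gathered}
\chi_t+\chi'''=4\kappa^3-2\kappa j,\qquad\rho_t+\rho'''=j',\\
j=3S\theta'^2+\kappa^2(S-1)^2(S+2).
\end{gathered}
\end{equation}

\begin{lemma}\label{asym}
Fix $x_1,x_2\in\R$ and a time $t$ with $v(t)\in L^2_{\loc}$. Let $\kappa\to\infty$ with $\Gamma$ bounded. Then $\theta_\pm\to0$ locally uniformly on $[0,T)\times\R$, and
\[
\psi_\pm(t,x_2)/\psi_\pm(0,x_1)=\exp\big(\pm4\kappa^3t\mp\kappa(x_2-x_1)+O(1)\big).
\]
\end{lemma}

\begin{proof}
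By Lemma \ref{pert}(a) and \eqref{ric}, cutting off $w$ outside a large interval changes $\theta$ and $\theta'$ on a given compact set by exponentially small amounts. In estimating them we may therefore assume that $w$ has compact support in $x$. Then $\theta^0=w+2\kappa Kw\to0$ uniformly, and Lemma \ref{pert}(b) applies.

At each time, Plancherel's theorem gives
\[
\|\theta^0\|_2\lesssim|\kappa|^{-1}\|v\|_2,\qquad|\kappa|\,\|(\theta^0)'\|_2^2\lesssim\|v\|_{H^{1/2}}^2 .
\]
The inequality $\|F'\|_4^2\le3\|F\|_\infty\|F''\|_2$ with $F=Kw$ gives
\[
|\kappa|^3\|\theta^0\|_4^4\lesssim\|w\|_\infty^2\|v\|_{H^{1/2}}^2 .
\]
Since $|j|\lesssim|\theta'|^2+|\kappa|^2|\theta|^4$, both $\kappa j$ and $\kappa\rho$ are bounded in $L^1_{\loc}$ of space-time.

Test \eqref{law} with a bump function $\phi$ of integral one, noting that $\int\phi'''\chi=2\kappa\int\phi''\rho$. We find
\[
\int\phi\,(\chi(t)-\chi(0))\,dx=4\kappa^3t+O(1).
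\]
At the times $0$ and $t$, the function $(\chi+\kappa x)'=-2\kappa\rho$ is $O(1/|\kappa|)$ in $L^1_{\loc}$. As $\psi_+=e^{\chi+\theta}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $u_i$ come from $(v_i,c_i)$, $i=1,2$, with common initial value $u_0$. Fix $x$, and fix a time $t$ at which both $v_i(t)$ are in $L^2_{\loc}$. For a solution $\psi$ of $L_{u_0}\psi=z\psi$, evolve it by Lemma \ref{lax} for $v_i$, with $\kappa_i^2=-z-c_i$. Let $\psi^{(i)}$ be the resulting value at $(t,x-6c_it)$. For a basis $\psi_a,\psi_b$ of solutions, with Wronskian $W$, put
\[
F(z)=\big(\psi_a^{(1)}\psi_b^{(2)}-\psi_b^{(1)}\psi_a^{(2)}\big)/W .
\]
This does not depend on the basis. The function $v_1(0)-v_2(0)$ is continuous, since its derivative is locally integrable. So there is a basis whose values $(y_1,\kappa_iy_2)$ at the origin are independent of $z$ for both $i$. By Lemma \ref{lax}, $F$ is entire and of finite order.

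The Weyl solutions of $v_1(0)$ and $v_2(0)$ give the same functions $\psi_\pm$, up to factors. To see this, take $z$ large and negative. Both candidates $\psi,\tilde\psi$ for $\psi_+$ are then positive and square integrable at $+\infty$, so $\int^\infty\psi^{-2}=\int^\infty\tilde\psi^{-2}=\infty$. If their Wronskian were nonzero, one of $\psi/\tilde\psi$ and $\tilde\psi/\psi$ would tend to $-\infty$. The claim extends to other $z$ by analyticity.

Now use the basis $\psi_\pm$, and let $z\to\infty$ along a ray other than $[0,\infty)$. We have
\[
4\kappa_i^3+6c_i\kappa_i=4(-z)^{3/2}+o(1).
\]
Lemmas \ref{weyl} and \ref{asym} therefore give
\[
\psi_\pm^{(i)}=\psi_\pm(0,x)\exp\big(\pm4(-z)^{3/2}t+O(1)\big).
\]
Also $\psi_+\psi_-/W=O(|z|^{-1/2})$ at $(0,x)$, because $\theta_\pm\to0$. Thus $F\to0$ along each such ray. By the Phragm\'en--Lindel\"of and Liouville theorems, $F\equiv0$.

So $\psi_+^{(1)}/\psi_-^{(1)}=\psi_+^{(2)}/\psi_-^{(2)}$ for all $x$. Fix a large negative $z$ and differentiate in $x$. Since Wronskians are constant, the positive functions $\psi_-^{(1)}$ and $\psi_-^{(2)}$ are proportional. They solve $L_{u_i(t)}\psi=z\psi$, so $u_1(t)=u_2(t)$.
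\end{proof}

\section{Global Existence}

In this section we prove Theorem \ref{T2}. Real Schwartz data give global Schwartz solutions of mKdV \cite{Ka}. We estimate such solutions in terms of the constant in \eqref{Q} alone.

We first construct a nonnegative conserved density. Let $\kappa=N\ge2$, and put $s=\theta_++\theta_-$ and $d=\theta_+-\theta_-$. For smooth $v$, equation \eqref{tsys} reads
\begin{align*}
\psi_t&=b\psi+(4N^3-2Nv^2-2Nv')\varphi,\\
\varphi_t&=-b\varphi+(4N^3-2Nv^2+2Nv')\psi,
\end{align*}
where $b=2v^3-v''-4N^2v$. Divide the three expressions $\psi_+\psi_-\mp\varphi_+\varphi_-$ and $-\psi_+\varphi_--\varphi_+\psi_-$ by the constant $\varphi_+\psi_--\psi_+\varphi_-$. This gives
\[
G_0=\frac{\cosh s}{\cosh d},\qquad G_1=\frac{\sinh s}{\cosh d},\qquad G_2=\tanh d .
\]
These functions satisfy
\[
G_0'=2vG_1,\quad G_1'=2vG_0+2NG_2,\quad G_2'=2NG_1,\quad\partial_tG_0=2bG_1+4Nv'G_2 ,
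\]
and consequently
\[
\partial_tG_0+G_0'''=(6v^2G_0+12NvG_2-12N^2G_0)' .
\]
Add the laws \eqref{law} for $\theta_+$ and $\theta_-$. We get
\begin{equation}\label{D}
\cD_t+\cD'''=J',\qquad\cD=\cosh s\,(\cosh d+\sech d)-2,
\end{equation}
where $J=6v^2(\cD+2)+6NvE_1+N^2E_2$ and
\begin{align*}
E_1&=\cosh2s\sinh2d+2\tanh d,\\
E_2&=2\cosh3s\cosh3d-6\cosh s\cosh d-12\cosh s\sech d+16 .
\end{align*}

\begin{lemma}\label{equiv}
Suppose that $\|\theta_\pm^0\|_\infty$ are less than a small absolute constant, where $\theta^0_\pm=(\partial_x\mp2N)^{-1}v$. Then $J\ge0$. For every bounded weight $\omega>0$ with $|\omega'|\le2\omega$,
\[
\int\cD\omega\asymp N^{-4}\int(p_N'^2+p_N^4)\omega,\qquad
\int h_N^2\omega\lesssim\int J\omega\lesssim\int(h_N^2+N^2\cD)\omega .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{pert}, $s$ and $d$ are uniformly small, so $\cD\asymp s^2+d^4$. Completing the square gives
\[
J=6(\cD+2)\Big(v+\frac{NE_1}{2\cD+4}\Big)^2+N^2\Xi,\qquad\Xi=E_2-\frac{3E_1^2}{2\cD+4}.
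\]
Both terms of $\Xi$ are even in $s$ and in $d$. Up to multiples of $s^6$, $s^4d^2$, $s^2d^4$ and $d^8$,
\[
E_2=12d^2+6s^4+42s^2d^2+4d^4+\tfrac{91}{30}d^6,\qquad
\frac{3E_1^2}{2\cD+4}=12d^2+18s^2d^2+4d^4+\tfrac{61}{30}d^6 .
\]
Hence $\Xi\asymp s^4+s^2d^2+d^6$. Since $E_1/(2\cD+4)=d+O(|d|^3+s^2|d|)$, we obtain
\[
J\asymp(v+Nd)^2+N^2(s^4+s^2d^2+d^6).
\]
Next, $\theta_\pm^0=-(p_N'\pm2Np_N)/(4N^2)$. By \eqref{r},
\[
\Big|s+\frac{p_N'}{2N^2}\Big|+\Big|d+\frac{p_N}N\Big|\lesssim Ne^{-2N|\cdot|}*(|s|+|d|)^3 .
\]
This convolution is bounded on $L^2(\omega)$ and on $L^4(\omega)$. Now $s^6+d^6$ is at most a small multiple of $\cD$, and it is also $O(N^{-2}J)$. Both assertions follow, the second because $v+Nd=h_N+N(d+p_N/N)$.
\end{proof}

\begin{proposition}\label{apriori}
Let $v$ be a Schwartz solution whose initial value satisfies \eqref{Q}, and let $T>0$. There are $N_0$ and $C$, depending only on $T$, $\alpha$ and the constant in \eqref{Q}, such that for $N\ge N_0$, $0\le t\le T$ and all $y$,
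\begin{equation}\label{bounds}
\int_y^{y+N^2}(p_N'^2+p_N^4)(t)\,dx\le CN^{2+\alpha},\qquad
\int_0^T\!\!\int_y^{y+1}h_N^2\,dx\,dt\le CN^{\alpha-2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\omega_\ell=\sech((x-y)/\ell)$. Suprema over $y$ of integrals against $\omega_\ell$ are comparable to suprema of integrals over intervals of length $\ell$. Let $A\ge\max(1,T)$ be a constant to be chosen, let $L=AN^2$, and put
\[
a_N=N^{-2}\sup_{t\le T,\,y}\int(p_N'^2+p_N^4)\omega_L,\qquad
b_N(\ell)=\frac{N^2}\ell\sup_y\int_0^T\!\!\int h_N^2\,\omega_\ell ,
\]
\[
\cA=\sup_{N\ge N_0}N^{-\alpha}a_N,\qquad\cB=\sup_{N\ge N_0}N^{-\alpha}b_N(AN^2).
\]
These are finite, and $\cA$ depends continuously on $T$. Let $a_N^0$ be the value of $a_N$ for $T=0$. Then $\cA^0=\sup_{N\ge1}N^{-\alpha}a_N^0$ is at most $A$ times a multiple of the constant in \eqref{Q}.

Assume for now that Lemma \ref{equiv} applies for all $N\ge N_0$ and $t\le T$. Testing \eqref{D} with $N^2\omega_L$ gives
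\begin{equation}\label{e1}
a_N\lesssim a_N^0+b_N(L)+(T/A)\,a_N .
\end{equation}
For $1\le\ell\le L$, test \eqref{D} with $N^2\phi$, where $\phi=\omega_L\int_{-\infty}^{(x-y)/\ell}\sech$. We have
\[
0<\phi\le\pi\omega_L,\qquad|\phi'''|\lesssim\ell^{-3}\omega_L,\qquad\phi'\ge\ell^{-1}\omega_\ell\omega_L-\pi L^{-1}\omega_L .
\]
Since $J\ge0$, Lemma \ref{equiv} yields the local smoothing estimate
\begin{equation}\label{e2}
b_N(\ell)\lesssim(1+T\ell^{-3})a_N+b_N(L).
\end{equation}

To close the estimates we bound the flux at frequency $N$ by local smoothing at a higher frequency $\Lambda N$. We have $h_N=h_{\Lambda N}+p_{\Lambda N}-p_N$ and
\begin{equation}\label{diff}
p_{\Lambda N}-p_N=-(\Lambda^2-1)\,\partial_x(4\Lambda^2N^2-\partial_x^2)^{-1}p_N' .
\end{equation}
The operator acting on $p_N'$ has norm $O(\Lambda/N)$ on $L^2(\omega_L)$. Therefore
\[
b_N(L)\le2\Lambda^{-2}b_{\Lambda N}(L)+C\Lambda^2(T/A)\,a_N .
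\]
Apply \eqref{e2} at frequency $\Lambda N$ with $\ell=AN^2$. It follows that
\[
\cB\le C\big(\Lambda^{\alpha-2}+\Lambda^2T/A\big)(\cA+\cB),
\]
with $C$ absolute. Choose $\Lambda$ large, and then $A$ large. Together with \eqref{e1}, this gives $\cA+\cB\le C_1\cA^0$ with $C_1\ge1$ absolute.

It remains to remove the assumption. Write $v=p_N+\sum_M(p_{2M}-p_M)$, with $M=N,2N,4N,\dots$. The operators $(\partial_x\mp2N)^{-1}\partial_x$ are uniformly bounded on $L^\infty$. So \eqref{diff} and \eqref{cube} give
\begin{equation}\label{small}
\|\theta_\pm^0\|_\infty\lesssim\sum_MM^{-1}\|p_M\|_\infty\lesssim(1+\cA)^{1/3}N^{(\alpha-1)/3}.
\end{equation}
Choose $N_0\ge2$ so that the right side is small enough for Lemma \ref{equiv} whenever $N\ge N_0$ and $\cA\le2C_1\cA^0$. A continuity argument in the length of the time interval, with $A$ and $N_0$ fixed, gives $\cA+\cB\le C_1\cA^0$ on $[0,T]$. Finally, apply \eqref{e2} with $\ell=1$.
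\end{proof}

We record some consequences. Let $\|\cdot\|_r$ be the supremum over $y$ of the norms in $L^r([0,T]\times[y,y+1])$. Put
\[
\Delta_M=p_{2M}-p_M=12M^2(16M^2-\partial_x^2)^{-1}h_M .
\]
By this formula, \eqref{diff} and \eqref{bounds},
\begin{equation}\label{dyad}
\|\Delta_M\|_\infty\lesssim M^{(1+\alpha)/2},\qquad\|\Delta_M\|_2+M^{-1}\|\Delta_M'\|_2\lesssim M^{\alpha/2-1}.
\end{equation}
Interpolating and summing over dyadic $M$, we find
\begin{equation}\label{five}
\begin{gathered}
\|h_N\|_2\lesssim N^{\alpha/2-1},\qquad\|p_N\|_2\lesssim1,\\
\|p_N'\|_2+\|p_N\|_6\lesssim N^{\alpha/2},\qquad\|p_N\|_\infty\lesssim N^{(1+\alpha)/2}.
\end{gathered}
\end{equation}
Similarly, $\sum_M\|\Delta_M\|_r$ converges at a geometric rate for some $r>3$. If $\alpha<1/2$, it does so for $r=4$.

\begin{proof}[Proof of Theorem \ref{T2}]
Take $c$, $v_0$ and the approximations from Lemma \ref{inv}. Let $v_n$ be the corresponding Schwartz solutions. Let $w_n$ be their primitives, chosen to solve the equation in \eqref{adm} with $w_n(0,0)=0$.

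Fix $T$. By \eqref{five}, the $v_n$ are locally bounded in $L^2_tH^{1/2}_x$, because $1-\alpha/2>1/2$. They are also locally bounded in $L^r$ for some $r>3$. By \eqref{diff}, $\Delta_M$ has a primitive of size $O(M^{(\alpha-1)/2})$. With \eqref{dyad}, this shows that the $w_n(t)$ are uniformly H\"older continuous of order $(1-\alpha)/2$ on unit intervals. By the equation and the $L^r$ bound, the averages $\int\phi w_n$, $\phi\in C_0^\infty$, are equicontinuous in $t$.

A subsequence of $w_n$ therefore converges locally uniformly on $[0,\infty)\times\R$. Each $p_N$ then converges locally uniformly, while $\|h_N\|_3\to0$ as $N\to\infty$, uniformly in $n$. So $v_n$ converges in $L^3_{\loc}$. The limit $v$ is admissible, has initial value $v_0$, and obeys \eqref{bounds}. Uniqueness is Theorem \ref{T1}.

For the last assertion, let $u_0^n\to u_0$ as stated, and apply Lemma \ref{inv} with a common $c$. The $u_0^n$ have primitives $Q_n$ that converge in $L^2_{\loc}$. The derivative of $v_0^n-Q_n$ is $c-(v_0^n)^2$, which is bounded in $L^1_{\loc}$. So the $v_0^n$ are precompact in $L^2_{\loc}$. The compactness argument above applies again, and Theorem \ref{T1} identifies every limit point.
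\end{proof}

\section{The Lifespan of Weak Solutions}

In this section we prove Theorem \ref{T3}. We begin by comparing Miura solutions with weak solutions.

\begin{lemma}\label{bounded}
(a) If $v$ is admissible and $v',v^2\in L^2_{\loc}$, then $B(v)$ is a weak solution and belongs to $C([0,T);H^{-1}_{\loc})$.

(b) Every weak solution in $L^\infty([0,T);L^2_{\ul})$, taken weakly continuous in $t$, is a Miura solution.
\end{lemma}

\begin{proof}
(a) Let $\kappa\to+\infty$ and localize as in Lemma \ref{asym}. By Lemma \ref{pert}, $-2\kappa\theta\to v$ locally in $L^2_tH^1_x\cap L^4$. Hence $4\kappa^2\rho\to v^2$ and $4\kappa^2j\to3v'^2+3v^4$ in $L^1_{\loc}$, and \eqref{law} gives
\[
(v^2)_t+(v^2)'''=3(v'^2+v^4)' .
\]
Adding the derivative of mKdV gives KdV for $B(v)$.

By \eqref{law}, for $\phi\in C_0^\infty$ the integrals $4\kappa^2\int\phi\rho(t)$ converge to a continuous function of $t$. This function equals $\int\phi v(t)^2$ whenever $v(t)\in L^2_{\loc}$. That is the case for almost every $t$, and hence, by weak continuity, for every $t$. So $v\in C([0,T);L^2_{\loc})$.

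(b) Let $u_\eps$ be the mollification of $u$ in $x$. For large $\kappa$, solve $m_\eps=K(u_\eps-m_\eps^2)$ by contraction in $L^\infty$. Then $v_\eps=m_\eps-\kappa\le-\kappa/2$ and $B(v_\eps)=u_\eps+c$, with $c=\kappa^2$. Replace $x$ by $x+6ct$. Then \eqref{miura} gives
\[
(\partial_x+2v_\eps)\operatorname{mKdV}(v_\eps)=3R_\eps',\qquad R_\eps=(u^2)_\eps-u_\eps^2 .
\]
Here $R_\eps$ is bounded in $L^\infty_tL^1_{\ul}$ and tends to zero in $L^1_{\loc}$. The inverse of $\partial_x+2v_\eps$ has an exponentially decaying kernel, so
\[
\operatorname{mKdV}(v_\eps)=3R_\eps-6(\partial_x+2v_\eps)^{-1}(v_\eps R_\eps)\to0\quad\text{in }L^1_{\loc}.
\]
The limit $v$ is a continuous solution of mKdV in $L^\infty_tH^1_{\ul}$. A primitive with a suitable time-dependent constant satisfies \eqref{adm}.
\end{proof}

We will also need an elementary fact about bilinear forms.

\begin{lemma}\label{diag}
Let $k$ be a finite measure on $\R^2$ with finite first moments, and put
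\[
k(F,G)(x)=\int F(x+y_1)G(x+y_2)\,dk(y).
\]
Suppose that $k(e^{i\xi\cdot},e^{-i\xi\cdot})=0$ for all real $\xi$. Then $k(F,G)=P'$, where
\[
\|P\|_1\le\|F\|_2\|G\|_2\int|y_2|\,d|k|
\]
in the uniformly local norms of space or of space-time.
\end{lemma}

\begin{proof}
The image of $k$ under $y\mapsto y_1-y_2$ vanishes. So we may take
\[
P(x)=\int\!\!\int_0^{y_2}F(x+y_1-y_2+\tau)G(x+\tau)\,d\tau\,dk(y).\qedhere
\]
\end{proof}

Let $v$ be the solution constructed in Theorem \ref{T2}. Fix $\beta$ as in \eqref{crit} and $\lambda>0$, and put $v_N=N^{-1}\beta(D/N)v'$. Let $\eta$ be smooth and nondecreasing, with $\eta(-\infty)=0$ and $\eta'\in C_0^\infty$. Let $\zeta$ be smooth and nonincreasing, equal to $1$ near $(-\infty,0]$ and to $0$ near $+\infty$. Define
\[
I_N=3\int_0^\infty\!\!\int\eta'(x)\zeta(t)\,v_N'^2\,dx\,dt,\qquad
H_N=\int\eta(x)\,\zeta\Big(\frac x{\lambda N^2}\Big)v_N(0,x)^2\,dx .
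\]

\begin{proposition}\label{transport}
If $3\xi^2<\lambda$ on $\operatorname{supp}\beta$, then $I_N\le H_N+CN^{2\alpha-1}$. If $3\xi^2>\lambda$ on $\operatorname{supp}\beta$, then $H_N\le I_N+CN^{2\alpha-1}$.
\end{proposition}

\begin{proof}
For fixed $N$, both $I_N$ and $H_N$ converge along the approximating sequence. So we may take $v$ to be a Schwartz solution and $N$ to be large. Fix $T>\sup\operatorname{supp}\zeta$, and write $p=p_N$, $h=h_N$.

The bounds \eqref{five} hold in the space-time norms $\|\cdot\|_r$. By \eqref{Q} and the same dyadic summation, they also hold at $t=0$ in the averaged norms
\[
\sup_y\Big(N^{-2}\int_y^{y+N^2}|\cdot|^r\,dx\Big)^{1/r}.
\]
Steps 1 and 2 are valid in both families of norms.

\emph{Step 1: expansion of $\rho$ and $j$.} Let $|\kappa|\asymp N$ and $\re\kappa>0$. We write $\lessapprox$ for inequality up to a constant times a fixed power of $\Gamma$. We have $\theta^0+p/2\kappa=Kh+Kp'/2\kappa$. From this, \eqref{five}, and the first inequality in \eqref{small} (with complex $\kappa$), we get
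\begin{equation}\label{th}
\begin{gathered}
\|\theta^0\|_\infty\lessapprox N^{(\alpha-1)/2},\qquad\|\theta^0+p/2\kappa\|_2\lessapprox N^{\alpha/2-2},\\
\|(\theta^0)'\|_2+\|\theta^0\|_6\lessapprox N^{\alpha/2-1}.
\end{gathered}
\end{equation}
Suppose that $\Gamma\le N^\eps$, with $\eps>0$ small and fixed. Then Lemma \ref{pert}(b) applies, and \eqref{r} gives
\[
\|r\|_2+\|r'\|_{6/5}\lessapprox N^{3\alpha/2-3},\qquad\|r'\|_2\lessapprox N^{3\alpha/2-2}.
\]
In particular $\theta$ also obeys \eqref{th}. By \eqref{r}, $r=r'/2\kappa-\frac23\theta^3+O(|\theta|^5)$. Since $\theta^2=(\theta^0)^2+2\theta r-r^2$, it follows that
\begin{align*}
\rho&=(\theta^0)^2-\theta^4+O\big(N^{-1}|\theta r'|+|r|^2+|\theta|^6\big),\\
j&=3(\theta^0)'^2+12\kappa^2\theta^4+O\big(|\theta\theta'|^2+|r'\theta'|+|r'|^2+N^2|\theta|^6\big).
\end{align*}
Also $\|\theta^4-(p/2\kappa)^4\|_1\lessapprox N^{2\alpha-5}$. H\"older's inequality now gives
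\begin{equation}\label{exp}
\begin{aligned}
\big\|\rho-(Kv)^2+\tfrac1{16}\kappa^{-4}p^4\big\|_1&\lessapprox N^{2\alpha-5},\\
\big\|j-3(Kv')^2-\tfrac34\kappa^{-2}p^4\big\|_1&\lessapprox N^{2\alpha-3}.
\end{aligned}
\end{equation}
For $\Gamma>N^\eps$ we redefine $\rho=j=0$. The law $\rho_t+\rho'''=j'$ is then still true. So is \eqref{exp}, with a larger power of $\Gamma$.

\emph{Step 2: integration in $\kappa$.} Define $\Omega\in C_0^\infty(0,\infty)$ by $\Omega(\xi^2)=\xi^2\beta(\xi)^2$. The Helffer--Sj\"ostrand formula \cite[\S2.2]{Da} gives
\[
\Omega(\tau)=\int(\tau-z)^{-1}d\mu(z),\qquad\tau\in\R .
\]
Here $\mu$ has compact support in $\re z>0$, and its density vanishes to infinite order on $\R$. Let $\nu$ be the image of $N^2\mu$ under $z\mapsto\kappa=\frac N2\sqrt{-z}$. Then $\int\Gamma^m\,d|\nu|\lesssim_mN^2$ for all $m$, and
\[
\int\frac{d\nu}{\xi^2+4\kappa^2}=\Omega(\xi^2/N^2),\qquad\int\kappa^{-2}d\nu=\int\kappa^{-4}d\nu=0 .
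\]
The last two identities express $\Omega(0)=\Omega'(0)=0$. Put $\bar\rho=\int\rho\,d\nu$ and $\bar\jmath=\int j\,d\nu$. The quartic terms in \eqref{exp} drop out, and
\[
\Big\|\bar\rho-\int(Kv)^2d\nu\Big\|_1\lesssim N^{2\alpha-3},\qquad
\Big\|\bar\jmath-3\int(Kv')^2d\nu\Big\|_1\lesssim N^{2\alpha-1}.
\]

\emph{Step 3: the quadratic terms.} The form
\[
k(F,G)=\int KF\cdot KG\,d\nu-F_NG_N
\]
satisfies the hypothesis of Lemma \ref{diag}. So do the derivatives $\partial_1^a\partial_2^bk$ for $a,b\in\{0,1\}$. These are measures with first moments $O(N^{a+b-1})$. Hence $k(v,v)=P_0'$, with $P_0=O(N^{-1})$ in the uniformly local $L^1$ norm, both in space-time and at $t=0$. Next write $v'=p'+h'$ and move the derivative from $h$ onto $k$. This gives $k(v',v')=P_1'$, where, in space-time,
\[
\|P_1\|_1\lesssim N^{-1}(\|p'\|_2+N\|h\|_2)^2\lesssim N^{\alpha-1}.
\]

\emph{Step 4: transport.} Test $\bar\rho_t+\bar\rho'''=\bar\jmath\,'$ with $\phi=\eta(x)\zeta(t+x/\lambda N^2)$:
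\[
\int\phi(0)\bar\rho(0)+\iint(\phi_t+\phi''')\bar\rho-\iint\phi'\bar\jmath=0 .
\]
Measure a function by the sum over $n$ of its suprema on $[0,T]\times[n,n+1]$. Then $\phi$ and $\phi_t$ have size $O(N^2)$, and every derivative of $\phi$ involving $\partial_x$ has size $O(1)$. By Steps 2 and 3, we may replace $\bar\rho$ by $v_N^2$ and $\bar\jmath$ by $3v_N'^2$, with total error $O(N^{2\alpha-1})$.

By \eqref{five}, $N\|v_N\|_2+\|v_N'\|_2\lesssim N^{\alpha/2}$. So we may drop the term with $\phi'''$, and replace $\eta'\zeta(t+x/\lambda N^2)$ by $\eta'\zeta(t)$. What remains is
\[
I_N=H_N+\iint\phi_t\Big(v_N^2-\frac{3v_N'^2}{\lambda N^2}\Big)+O(N^{2\alpha-1}).
\]
Let $\pm$ be the sign of $1-3\xi^2/\lambda$ on $\operatorname{supp}\beta$. Define $\tilde v_N$ like $v_N$, but with $|1-3\xi^2/\lambda|^{1/2}\beta$ in place of $\beta$. By Lemma \ref{diag}, the bracket equals $\pm\tilde v_N^2+P_2'$ with $\|P_2\|_1\lesssim N^{-1}$. Since $\phi_t\le0$, both inequalities follow.
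\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
As $\alpha<1/2$, we have $v\in L^4_{\loc}$. So $u\in L^2_{\loc}$ if and only if $v'\in L^2_{\loc}$. The last sentence of the theorem then follows from Lemma \ref{bounded}(a). The error in Proposition \ref{transport} is integrable with respect to $dN/N$. It remains to interpret $I_N$ and $H_N$.

Take $\eta'=\phi_0^2$ with $\phi_0\in C_0^\infty$, and $\beta\ne0$. The commutator of $\phi_0$ with $N^{-1}\beta(D/N)\partial_x$ has norm $O(N^{-1})$ from $L^2_{\ul}$ to $L^2$. Composed with $\partial_x$, it has norm $O(1)$. Writing $v'=p_N'+h_N'$, we get
\[
\|\phi_0v_N'-(\phi_0v')_N\|_{L^2([0,T']\times\R)}\lesssim N^{\alpha/2-1}
\]
for each finite $T'$. Plancherel's theorem now gives
\begin{equation}\label{I}
\int_1^\infty I_N\frac{dN}N<\infty\quad\Longleftrightarrow\quad\int_0^\infty\!\!\int\zeta(t)\phi_0^2\,v'^2\,dx\,dt<\infty .
\end{equation}

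At $t=0$ we have $v_N=N^{-1}\beta(D/N)(u_0-v_0^2)$. On intervals of length $N^2$, the three terms of $\beta(D/N)(p_N^2+2p_Nh_N+h_N^2)$ have $L^2$ norms bounded by multiples of
\[
N^{-1}\|p_N\|_\infty\|p_N'\|_{L^2},\qquad\|p_N\|_\infty\|h_N\|_{L^2},\qquad N^{1/2}\|h_N\|_{L^2}^2 .
\]
Each of these is $O(N^{\alpha+1/2})$, by \eqref{Q} and \eqref{five}. So \eqref{crit}, with $T'$ in place of $T$, is equivalent to
\begin{equation}\label{H}
\int_1^\infty\!\!\int_0^{3T'N^2}v_N(0,x)^2\,dx\,\frac{dN}N<\infty .
\end{equation}
Since $v_0\in L^2_{\ul}$, the lower limit $x=0$ may be replaced by any other constant.

Let $T_1<T_2<T_*$. Choose $\zeta=1$ on $(-\infty,T_1]$ and $\zeta=0$ on $[T_1+\eps,\infty)$. Choose $\beta$ supported in $1<|\xi|<1+\eps$, and $\lambda=3(1+\eps)^2$. For small $\eps$ we have $\lambda(T_1+\eps)\le3T_2$. Then \eqref{H} with $T'=T_2$ shows that $H_N$ is integrable with respect to $dN/N$. By Proposition \ref{transport} and \eqref{I}, $\phi_0v'\in L^2([0,T_1]\times\R)$ for every $\phi_0$.

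Conversely, let $v'\in L^2_{\loc}([0,T)\times\R)$ and $T_1<T$. Choose $\zeta=1$ on $(-\infty,T_1]$, with $\sup\operatorname{supp}\zeta<T$. Choose $\eta=1$ on $[0,\infty)$ and $\lambda=3$, and let $\beta$ be arbitrary. Then \eqref{I} and Proposition \ref{transport} give \eqref{H} with $T'=T_1$. Hence $T\le T_*$.
\end{proof}

\section{Examples and Obstructions}

In this section we prove Corollary \ref{C} and Theorem \ref{T4}.

\begin{proof}[Proof of Corollary \ref{C}]
(i) For data in $H^{-1}(\R)$, \eqref{crit} follows from Plancherel's theorem. For data in $H^s_{\ul}$, the inner integral is $O(N^{2-2s})$. So $T_*=\infty$, and Theorem \ref{T3} applies.

(ii) Choose a Schwartz function $\Theta\ge0$ with $\Theta(0)=0$, $\Theta\ge1$ on $[1,2]$, and $\operatorname{supp}\hat\Theta\subset[-1,1]$. Split the integers $m\ge2$ into consecutive blocks $E_n$ of length $n^4$, $n\ge1$. For $m\in E_n$ put $\ell_m=16^m/n$. Let $P_n$ be a multiple of $2\pi$ that exceeds all these $\ell_m$, and set
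\[
u_0(x)=\sum_{n\ge1}n^{-2}\sum_{m\in E_n}\cos(4^mx)\sum_{i\in\mathbb Z}\Theta\Big(\frac{x-iP_n}{\ell_m}\Big).
\]
Within a block the $\ell_m$ form a geometric progression, and $\Theta(0)=0$. Hence
\[
\sum_{m\in E_n}\Theta(x/\ell_m)\le C(1+|x|/P_n)^{-2}
\]
uniformly in $n$. So $u_0$ is a uniformly convergent sum of continuous periodic functions, and is Bohr almost periodic.

The $m$th term has its frequencies in $\big||\xi|-4^m\big|\le1$. Let $\beta=1$ on $3/2\le|\xi|\le3$, with support in $1<|\xi|<4$. For $0.4\le N/4^m\le0.6$, the operator $\beta(D/N)$ picks out exactly the $m$th term. Given $T>0$, we have $2\ell_m\le3TN^2$ once $n$ is large. The inner integral in \eqref{crit} is then at least a constant times $n^{-5}N^2$. Since $\sum_nn^{-5}|E_n|=\infty$, we get $T_*=0$. Now apply Theorems \ref{T1} and \ref{T3} and Lemma \ref{bounded}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
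Take $\kappa=1$ and $n=-\chi$, so that $n'=S\ge1$. By \eqref{law},
\[
n_t+n'''\ge2S^3-6S .
\]
Let $\phi$ be the function from Lemma \ref{weyl}, normalized to have integral one, and put $\bar n=\phi*n$. Since $|\phi''|\le C\phi^{1/3}$, the inequalities of Young and Jensen give
\[
\bar n_t\ge(2-\eps)(\bar n')^3-C_\eps .
\]
Let $T_1<T$. Integrate along the line $x=L(1-t/T_1)$, minimizing the derivative of $\bar n$ along it over $\bar n'\ge0$. We obtain
\[
\bar n(0,L)\le\tfrac23L^{3/2}\big((6-3\eps)T_1\big)^{-1/2}+C ,
\]
with $C$ independent of $L$.

At $t=0$, the positive solution $\psi_+$ is square integrable at $+\infty$. For any $\gamma'<\gamma$ it satisfies $\psi_+''\ge\gamma'x\psi_+$ for large $x$. Comparison with the Airy function gives $\psi_+\le C\exp(-\frac23\sqrt{\gamma'}\,x^{3/2})$. Moreover
\[
(e^{2n})'=(1/\cN)'=(\psi_+^2+\varphi_+^2)/\cN^2\ge\psi_+^{-2}.
\]
Therefore $\bar n(0,L)\ge(\frac23\sqrt{\gamma'}-o(1))L^{3/2}$. Letting $L\to\infty$ gives $\gamma'(6-3\eps)T_1\le1$.
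\end{proof}

\appendix
\section{Related Work}\label{rel}

\textit{Decaying data.} The construction in \cite{KPST} follows Tsutsumi \cite{Ts}. Buckmaster and Koch \cite{BK} reached all of $H^{-1}(\R)$ by inverting the Miura map after a Galilean transformation, as we do in Lemma \ref{inv}. By Lemma \ref{bounded}(b) and Theorem \ref{T2}, our solutions agree with those of \cite{KV} for data in $H^{-1}(\R)$.

\textit{Non-decaying data.} Kotani \cite{Ko} constructed the KdV flow for smooth ergodic data. Kong, Kotani and Zhang \cite{KKZ} treat bounded data with sufficiently many bounded derivatives, a case they credit to Zhang, as well as certain smooth data that are unbounded below. Their solutions are classical; we do not address higher regularity. Rough data have been handled under structural assumptions, such as white noise \cite{KMV} and Miura potentials that vanish on a right half-line \cite{GRR}. For the defocusing NLS equation with non-decaying data, see \cite{Kl}.

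Chapouto, Killip and Vi\c{s}an \cite{CKV} emphasized the lack of a priori bounds for bounded data. They left open global existence even for a sum of two square waves. Corollary \ref{C}(i) gives a global weak solution for such data, though we do not show that it stays bounded. They also found almost periodic data whose evolution under the linear Airy equation concentrates infinite $L^2$ norm. Corollary \ref{C}(ii) rests on the same focusing mechanism.

\textit{Uniqueness.} Uniqueness was known for bounded solutions \cite{CKV}, for the Gardner equation in a Kato class \cite{KKL}, and for Green solutions in $C_tH^{-1}(\R)$ \cite{Ou}. Each of these results assumes boundedness or decay at infinity. Invariance of the Weyl solutions is known for bounded classical solutions; see \cite{LY}. The entire function in the proof of Theorem \ref{T1} is modeled on Bennewitz's proof of the Borg--Marchenko theorem \cite{Be}. Theorem \ref{T4} is analogous to the growth restriction of Aronson and Caffarelli \cite{AC} for the porous medium equation.

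\textit{Conservation laws.} Local smoothing from a local conservation law goes back to Kato \cite{Ka}. The use of Green's function densities at low regularity is due to \cite{KV}. For mKdV, it was developed in \cite{HKV}, which also takes differences of such densities to localize in frequency. The identities for $G_0,G_1,G_2$ appear there and in \cite{FKV}. The substitution $v=\theta'-\kappa\sinh2\theta$ is the classical link between mKdV and the Calogero--Degasperis--Fokas equation.

\begin{thebibliography}{KPST}
\bibitem[AC]{AC} D. G. Aronson, L. A. Caffarelli, The initial trace of a solution of the porous medium equation, Trans. Amer. Math. Soc. 280 (1983).
\bibitem[Be]{Be} C. Bennewitz, A proof of the local Borg--Marchenko theorem, Comm. Math. Phys. 218 (2001).
\bibitem[BK]{BK} T. Buckmaster, H. Koch, The Korteweg--de Vries equation at $H^{-1}$ regularity, arXiv:1112.4657.
\bibitem[CKV]{CKV} A. Chapouto, R. Killip, M. Vi\c{s}an, Bounded solutions of KdV: uniqueness and the loss of almost periodicity, Duke Math. J. 173 (2024), 1227--1267.
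\bibitem[Da]{Da} E. B. Davies, Spectral Theory and Differential Operators, Cambridge Univ. Press, 1995.
\bibitem[FKV]{FKV} J. Forlano, R. Killip, M. Vi\c{s}an, Invariant measures for mKdV and KdV in infinite volume, preprint, 2024.
\bibitem[GRR]{GRR} S. Grudsky, C. Remling, A. Rybkin, The inverse scattering transform for the KdV equation with step-like singular Miura initial profiles, arXiv:1412.2184.
\bibitem[HKV]{HKV} B. Harrop-Griffiths, R. Killip, M. Vi\c{s}an, Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$, arXiv:2003.05011.
\bibitem[KPST]{KPST} T. Kappeler, P. Perry, M. Shubin, P. Topalov, The Miura map on the line, arXiv:math/0506411.
\bibitem[Ka]{Ka} T. Kato, On the Cauchy problem for the (generalized) Korteweg--de Vries equation, Adv. Math. Suppl. Stud. 8 (1983), 93--128.
\bibitem[KMV]{KMV} R. Killip, J. Murphy, M. Vi\c{s}an, Invariance of white noise for KdV on the line, Invent. Math. 222 (2020).
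\bibitem[KV]{KV} R. Killip, M. Vi\c{s}an, KdV is well-posed in $H^{-1}$, Ann. of Math. 190 (2019), 249--305.
\bibitem[Kl]{Kl} F. Klaus, Global well-posedness of defocusing cubic NLS in $M^{\infty,1}(\R)$, arXiv:2609.29147.
\bibitem[KKL]{KKL} F. Klaus, H. Koch, B. Liu, Well-posedness for the KdV hierarchy, preprint, 2023.
\bibitem[KKZ]{KKZ} X. Kong, S. Kotani, S. Zhang, Global flows for the KdV hierarchy with initial conditions having no restriction on Schr\"odinger spectra, arXiv:2611.29422.
\bibitem[Ko]{Ko} S. Kotani, Construction of KdV flow: a unified approach, arXiv:2107.05428.
\bibitem[LY]{LY} M. Luki\'c, G. Young, Uniqueness of solutions of the KdV-hierarchy via Dubrovin-type flows, arXiv:1910.10237.
\bibitem[Ou]{Ou} Z. Ouyang, Unconditional uniqueness of KdV and mKdV Green solutions at low regularity, arXiv:2611.09885.
\bibitem[Ts]{Ts} Y. Tsutsumi, The Cauchy problem for the Korteweg--de Vries equation with measures as initial data, SIAM J. Math. Anal. 20 (1989).
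\end{thebibliography}

\end{document}
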